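\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\lct}{\mathrm{lct}}
\newcommand{\Val}{\mathrm{Val}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ratrk}{ratrk}
\DeclareMathOperator{\trdeg}{tr.deg}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{theoremA}{Theorem A}
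\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{The Jonsson--Musta\c{t}\u{a} conjecture in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, on a regular $F$-finite scheme of characteristic $p>0$, every valuation computing the log canonical threshold or a jumping number of a graded sequence of ideals is Abhyankar. This is the strong form of the conjecture of Jonsson and Musta\c{t}\u{a}, as formulated in positive characteristic by Canton. There is no restriction on $p$ or on the dimension, and the result extends to Cartier subalgebras on normal varieties. We deduce it from a metric criterion: a valuation at which the log discrepancy has finite descending slope is Abhyankar. The proof uses neither resolution of singularities nor the minimal model program.
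\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In characteristic zero, the log canonical threshold of an ideal is computed by a divisor on a log resolution. A graded sequence of ideals need not have a log resolution, and its threshold need not be computed by any divisor. Jonsson and Musta\c{t}\u{a} showed that it is always computed by a real valuation, and conjectured that every such valuation is quasi-monomial \cite{JM}. The weak form of their conjecture asks only for one quasi-monomial computing valuation. Both forms predict a finiteness property of sequences that are not finitely generated.

Jonsson and Musta\c{t}\u{a} proved the conjecture in dimension two. Xu proved the weak form for log canonical thresholds, using boundedness of complements \cite{Xu}. A recent preprint of Bao, Guan, Mi, Sun, Yuan, and Zhou proves the full conjecture, using strong openness and Skoda's $L^2$ division theorem \cite{BGMSYZ}. These results are in characteristic zero, and the tools behind the last two are not available in characteristic $p$.

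\subsection{The conjecture in positive characteristic}
Canton \cite{Can} used $p^{-e}$-linear maps to define a log discrepancy $A(v;\cD)$ for every valuation $v$ and Cartier subalgebra $\cD$ on an integral scheme $X$ of characteristic $p$. For the subalgebra attached to a pair whose index is prime to $p$, this is the classical log discrepancy on divisorial valuations. It agrees with the definition of \cite{JM} whenever log resolutions exist. For a nonzero ideal $\fq$ and a graded sequence $\fa_\star$ of nonzero ideals, set
\[
\lct^\fq(\cD,\fa_\star)=\inf_v \frac{A(v;\cD)+v(\fq)}{v(\fa_\star)},
\qquad v(\fa_\star)=\inf_{m}\frac{v(\fa_m)}{m},
\]
where $v$ runs over the valuations centered on $X$ with $v(\fa_\star)>0$. A valuation attaining the infimum \emph{computes} the threshold. Canton proved that computing valuations exist on regular $F$-finite schemes. He conjectured \cite[\S7.3]{Can} that they are \emph{Abhyankar}, that is,
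\[ \ratrk(v)+\trdeg_X(v)=\dim\cO_{X,c_X(v)}. \]
Here $c_X(v)$ is the center of $v$, and $\trdeg_X(v)$ is the transcendence degree of the residue field of $v$ over that of its center. On a variety over a perfect field, Abhyankar valuations are locally quasi-monomial \cite{KK}.

\subsection{Statement of results}

\begin{mainthm}
Let $X$ be an integral noetherian scheme of characteristic $p>0$ that is either regular and $F$-finite, or a normal variety over an $F$-finite field. Let $\cD$ be a Cartier subalgebra on $X$ that is nonzero in some positive degree, and let $\fq$ and $\fa_\star$ be as above. If $0\le\lct^\fq(\cD,\fa_\star)<\infty$, then every valuation computing $\lct^\fq(\cD,\fa_\star)$ is Abhyankar.
\end{mainthm}

Together with Canton's existence theorem, this settles both versions of his conjecture. Below, $\mathcal J$ denotes the asymptotic multiplier ideal of \cite{Can}.

\begin{theoremA}
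Let $X$ be regular and $F$-finite, let $\cD$ be strongly $F$-regular, and suppose $\lambda=\lct^\fq(\cD,\fa_\star)<\infty$. Every valuation computing $\lambda$ is Abhyankar. Each generic point of the zero locus of $(\mathcal J(\cD\cdot\fa_\star^\lambda):\fq)$ is the center of an Abhyankar valuation computing $\lambda$.
\end{theoremA}

In the absence of log resolutions, the Main Theorem has content even for a single ideal or a single pair.

\begin{theoremB}
Let $X$ and $\cD$ be as in the Main Theorem, and suppose $A(-;\cD)\ge0$ on $\Val_X$. Then every nontrivial $v\in\Val_X$ with $A(v;\cD)=0$ is Abhyankar.
\end{theoremB}

These statements follow from a result that does not mention ideals. Let $R$ be a regular domain of finite type and positive dimension over an $F$-finite field $k$, with fraction field $K$. Suppose that $T$ generates the $p^{-1}$-linear maps on $R$, and write $A(v)=A(v;T)$. A choice of generators for $R$ defines a degree function on $R$. For valuations $v,w$ of $K/k$, let $d(v,w)$ be the least $\delta\in[0,\infty]$ such that $|v(g)-w(g)|\le\delta\deg g$ for all nonzero $g\in R$.

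\begin{theoremC}
Let $v$ be a valuation of $K/k$ with $A(v)<\infty$. Suppose that, for some $\kappa>0$,
\[ A(w)\ge A(v)-\kappa\, d(v,w)\quad\text{for all valuations $w$ of $K/k$.} \]
Then $v$ is Abhyankar. More precisely, for every $\theta>0$ there is $\kappa_0$, independent of $v$, such that if $\kappa\ge\kappa_0$, then $K$ has a $v$-orthogonal basis over $K^p$ consisting of elements of $R$ of degree at most $\kappa^{1+\theta}$.
\end{theoremC}

Here is the idea of the proof. The number $A(v)$ is a supremum over elements of $R$, and $v$ is Abhyankar as soon as this supremum is attained. We prove attainment, with a degree bound, by descending induction on the number of functions in which $v$ is known to be monomial. Two deformations of valuations are used. The first makes a valuation monomial in one more function, at a small cost in log discrepancy. With the inductive hypothesis and Ekeland's principle, it produces valuations near $v$ that have small slope and attain the supremum. The second moves such a valuation toward $v$. If the supremum is not attained at $v$, this creates a very small nonzero value on a rational function of controlled degree. Repeating the step $\dim R+1$ times creates more values than the Hilbert function of $R$ allows.

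Several ingredients have antecedents. The metric $d$ is a form of the $d_\infty$-metric on valuations of linear growth \cite{BJ}. Our deformations are modeled on geodesics between filtrations \cite{XZ,BLXZ}. The passage from orthogonal bases over $K^p$ to the Abhyankar property is due to Datta and Smith \cite{DS}. The proof in \cite{BGMSYZ} also ends by counting values.

\subsection{Structure of the Paper}
Section \ref{s:notation} fixes notation. In Section \ref{s:degree} we study how well the log discrepancy is approximated in bounded degree. Section \ref{s:deform} constructs the two deformations, and Section \ref{s:slope} proves Theorem C. In Section \ref{s:lct} we deduce the Main Theorem and Theorems A and B.

\section{Notation and background}\label{s:notation}

\subsection{Conventions}
Valuations are real valued and written additively, and semivaluations may take the value $+\infty$ on nonzero elements. We write $q=p^e$ and $a_+=\max(a,0)$. The letter $C$ denotes a sufficiently large constant that may change from line to line. In Sections \ref{s:notation}--\ref{s:slope} it depends only on the data of \S\ref{ss:setup}, and in Section \ref{s:slope} also on $\theta$.

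\subsection{Log discrepancies}
Let $\psi$ be a nonzero $p^{-e}$-linear map on a field, so that $\psi$ is additive and $\psi(a^qg)=a\psi(g)$. For a valuation $v$ of the field, set
\[ A(v;\psi)=\sup_{\psi(g)\ne0}\frac{v(g)-q\,v(\psi(g))}{q-1}=\sup_{\psi(u)=1}\frac{v(u)}{q-1}. \]
Iterating the defining inequality gives $A(v;\psi^j)\le A(v;\psi)$. Equality holds, since $\psi(u)=1$ implies $\psi^j(u^{(q^j-1)/(q-1)})=1$. Thus this is the definition of \cite[\S3]{Can}. If $\psi\cdot b$ denotes the map $g\mapsto\psi(bg)$, then
\begin{equation}\label{e:twist}
A(v;\psi\cdot b)=A(v;\psi)-v(b)/(q-1).
\end{equation}
For a Cartier subalgebra $\cD$, the number $A(v;\cD)$ is the supremum of $A(v;\psi)$ over the nonzero homogeneous $\psi$ of positive degree in the stalk of $\cD$ at $c_X(v)$.

\subsection{The standing setup}\label{ss:setup}
Through Section \ref{s:slope}, let $k,R,K,T$ be as in Theorem C, and let $n=\dim R$. Thus $T$ generates $\Hom_R(F_*R,R)$ over $F_*R$. For real $m\ge0$, let $R_m$ be the span of the monomials of degree at most $m$ in the chosen generators. For $g\neq0$, let $\deg g$ be the least $m$ with $g\in R_m$. A \emph{fraction of degree at most $m$} is a quotient of two nonzero elements of $R_m$. We use three standard facts.
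\begin{enumerate}
\item[(F1)] For large integers $m$, $\dim_kR_m$ is a polynomial in $m$ of degree $n$. Also $P:=[K:K^p]=p^n[k:k^p]$.
\item[(F2)] There is $C_0$ with $\deg T^e(g)\le(\deg g)/q+C_0$ for all $e$ and all $g\in R$ with $T^e(g)\neq 0$. Indeed, $T$ lifts to a polynomial ring, where it is the standard generator composed with multiplication by a fixed polynomial. This is Anderson's contraction property \cite{And}.
\item[(F3)] There are finitely many $s_i,s_i'\in R$ with $z=\sum_iT(zs_i)^ps_i'$ for all $z\in K$. This is the dual basis lemma for the projective module $F_*R$.
\end{enumerate}

Let $\cX$ be the space of semivaluations on $R$ that are trivial on $k$, with the topology of pointwise convergence. They may take negative values. The function
\[ A(x)=\sup\Big\{\frac{x(g)-p\,x(Tg)}{p-1}: g\in R,\ x(Tg)<\infty\Big\} \]
is lower-semicontinuous on $\cX$, and equals $A(x;T)$ if $x$ is a valuation. If $A(x)<\infty$, then the kernel $I$ of $x$ satisfies $T(I)\subseteq I$. By (F3), $I\subseteq I^2$, so $I=0$. Hence
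\[ \cV=\{x\in\cX:A(x)<\infty\} \]
consists of valuations of $K$. For a valuation $x$ and $y\in\cX$, put
\[ d_m(x,y)=\frac1m\sup_{0\ne g\in R_m}|x(g)-y(g)|,\qquad\text{so that } d=\sup_{m\ge1}d_m. \]

\begin{definition}
A point $x$ of a subset $\cF\subseteq\cV$ has \emph{slope at most $\eta$ on $\cF$} if $A(y)\ge A(x)-\eta\,d(x,y)$ for all $y\in\cF$.
\end{definition}

Since $k$ is trivially valued, a valuation induces a finite filtration on each finite-dimensional $k$-subspace of $K$. So it takes finitely many values there, and every orthogonal family extends to an orthogonal basis. The sum of the values of an orthogonal basis does not depend on the basis.

\subsection{Two results from analysis}
We use Ekeland's principle \cite{Eke} in the following form. Let $\Phi$ be a lower-semicontinuous function from a complete metric space to $\R\cup\{\infty\}$ that is bounded below, and let $\Phi(z)<\infty$. Then there is a point $x$ with
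\begin{equation}\label{e:ekeland}
\Phi(x)+d(z,x)\le\Phi(z),\qquad \Phi(y)\ge\Phi(x)-d(x,y)\ \text{ for all } y.
\end{equation}
We also use Berkovich's theorems that the spectrum of a nonzero commutative Banach ring is nonempty and compact, and that the spectral radius of an element is the maximum of its absolute value on the spectrum \cite[Theorems 1.2.1 and 1.3.1]{Ber}.

\section{Log discrepancies in bounded degree}\label{s:degree}

\subsection{The error function}
Fix $m_*\ge\max(1,2C_0)$ with $T(R_{m_*})\ne0$. For $m\ge m_*$ we have $T(R_m)\subseteq R_m$. For a valuation $x$ and such an $m$, set
\[ \alpha_x(m)=\max_{g\in R_m,\ Tg\ne0}\frac{x(g)-p\,x(Tg)}{p-1},\qquad \err_x(m)=A(x)-\alpha_x(m). \]
Arguments of $\alpha$ and $\err$ are always understood to be at least $m_*$. The error is nonnegative and nonincreasing in $m$. The number $(p-1)\alpha_x(m)$ is the value of $x$ on a fraction $g/T(g)^p$ of degree at most $pm$, and
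\begin{equation}\label{e:lip}
|\alpha_x(m)-\alpha_y(m)|\le3m\,d_m(x,y).
\end{equation}
Let $x\in\cV$ and $g\in R$. Estimating the first $e-1$ applications of $T$ by $A(x)$, and the last by $\alpha_x(m)$, gives
\begin{equation}\label{e:iterate}
x(T^eg)\ge\frac{x(g)-(q-1)A(x)}{q}+\frac12\err_x(m)\qquad\text{if }T^{e-1}g\in R_m.
\end{equation}

\subsection{Orthogonal bases}
Call $c_1,\dots,c_i\in K^\times$ \emph{$\sigma$-orthogonal} for $x$ if
\[ x\Big(\sum_l a_l^pc_l\Big)\le\min_lx(a_l^pc_l)+\sigma\quad\text{for all }a_l\in K. \]
Orthogonal means $0$-orthogonal.

\begin{lemma}\label{l:basis}
Let $x\in\cV$. Then $K$ has a basis $c_1,\dots,c_P\in R_{Cm}$ over $K^p$ that is $\sigma$-orthogonal for $x$, with $\sigma=C\,\err_x(m)$.
\end{lemma}

\begin{proof}
Start with $c_1=1$ and $\sigma=0$. Suppose that $i<P$ and $j\ge m$, and that $c_1,\dots,c_i\in R_j$ are $\sigma$-orthogonal, with $K^p$-span $L$. Put $\sigma'=\sigma+(p-1)\err_x(m)$. By (F1), we can take $M=Cj$ with
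\begin{equation}\label{e:dimcount}
[k:k^p]\dim R_{pM}>(P-1)\dim R_{M+2j}.
\end{equation}
It suffices to find a nonzero $c\in R_{pM+j}$ with $x(c-\ell)\le x(c)+\sigma'$ for all $\ell\in L$. Then $c_1,\dots,c_i,c$ are $(\sigma+\sigma')$-orthogonal, and we finish after $P-1$ steps.

Suppose there is no such $c$, and let $0\ne z\in R_{pM}$. Choose $\ell_l\in L$ with $x(zc_l-\ell_l)>x(zc_l)+\sigma'$. The $zc_l$ are $\sigma$-orthogonal and $\sigma'\ge\sigma$, so the $\ell_l$ are $\sigma$-orthogonal. They therefore form a basis of $L$. Let $g\in R_m$ compute $\alpha_x(m)$, and choose $\ell=\sum a_l^p\ell_l$ with $x(g-\ell)>x(g)+\sigma'$. Each term $a_l^p\ell_l$ has value at least $x(g)-\sigma$. Thus
\[ g=\sum_l a_l^pzc_l+r,\qquad x(r)>x(g)+(p-1)\err_x(m). \]
Now $p\,x(Tr)\ge x(r)-(p-1)A(x)>p\,x(Tg)$. Hence $Tr\ne Tg$, and some $T(zc_l)$ is nonzero. So $z\mapsto(T(zc_l))_l$ is an injective $k$-linear map $F_*R_{pM}\to R_{M+2j}^{\oplus i}$. This contradicts \eqref{e:dimcount}.
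\end{proof}

\begin{corollary}[cf.\ \cite{DS}]\label{c:abh}
If $x\in\cV$ and $\err_x(m)=0$ for some $m$, then $x$ is an Abhyankar valuation of $K/k$.
\end{corollary}

\begin{proof}
Let $\Gamma$ be the value group and $k_x$ the residue field. Group the elements of an orthogonal basis by their values modulo $p\Gamma$. The elements of one group, rescaled to have value zero, have residues that are independent over $k_x^p$. Hence
\[ p^n[k:k^p]=P\le[\Gamma:p\Gamma]\,[k_x:k_x^p]\le p^{\ratrk(x)+\trdeg(k_x/k)}[k:k^p]. \]
So equality holds in Abhyankar's inequality.
\end{proof}

The pairing $(z,z')\mapsto T(zz')^p$ is nondegenerate over $K^p$. Let $c_1^*,\dots,c_P^*$ be the basis dual to that of Lemma \ref{l:basis}. By Cramer's rule,
\begin{equation}\label{e:dual}
z=\sum_iT(zc_i)^pc_i^*\ \ (z\in K),\qquad c_i^*=c_i'/\Delta\ \text{ with }c_i',\Delta\in R_{Cm}.
\end{equation}

\begin{lemma}\label{l:extremal}
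For every $z\in K^\times$ there is an $i$ with
\[ p\,x(T(zc_i))\le x(zc_i)-(p-1)A(x)+\sigma. \]
Moreover, $x(c_ic_i^*)\ge(p-1)A(x)-\sigma$ for every $i$.
\end{lemma}

\begin{proof}
Choose $u$ with $Tu=1$ and $x(u)\ge(p-1)A(x)-\varepsilon$, and write $u/z=\sum a_i^pc_i$. Then $\sum a_iT(zc_i)=1$, so $x(a_iT(zc_i))\le0$ for some $i$. Also $x(a_i^pc_i)\ge x(u/z)-\sigma$. This gives the first inequality up to $\varepsilon$. There are finitely many indices, so we may let $\varepsilon\to0$. For $z=c_i^*$ the index must be $i$, which gives the second inequality.
\end{proof}

\subsection{Distances}

\begin{lemma}\label{l:growth}
Let $B$ be a ring with an increasing multiplicative filtration $(B_D)_{D\ge0}$, with $1\in B_0$. Let $x$ be a valuation and $y$ a semivaluation on $B$, and put $\Lambda(D)=\sup_{0\ne z\in B_D}(x(z)-y(z))$. Suppose $j>0$, $\tau\ge0$, and
\[ \Lambda(D)\le p\,\Lambda(D/p+j)+\tau\quad\text{for all }D. \]
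Then $\Lambda(D)\le2D(\Lambda(M)+\tau)/M$ for all $M\ge4j$ and $D>0$.
\end{lemma}

\begin{proof}
Put $D_0=M$ and $D_{i+1}=p(D_i-j)$. Then $D_i\ge p^iM/2$ and $\Lambda(D_i)\le p^i(\Lambda(M)+\tau)$. For $z\in B_D$, apply this to $z^{\lfloor D_i/D\rfloor}$ and let $i\to\infty$.
\end{proof}

\begin{proposition}\label{p:distance}
Let $x\in\cV$, $y\in\cX$, and $M\ge Cm$, and suppose $d_M(x,y)<\infty$.
\begin{enumerate}
\item For $0\neq g\in R$, we have $y(g)\ge x(g)-C\big(d_M(x,y)+\err_x(m)/M\big)\deg g$.
\item If $y\in\cV$, then
\[ d(x,y)\le C\,d_M(x,y)+C\,\frac{\err_x(m)+(A(y)-A(x))_+}{M}. \]
\end{enumerate}
In particular, $d$ is finite on $\cV$.
\end{proposition}

\begin{proof}
Use the bases above. If $g\in R_D$, then $T(gc_i)\in R_{D/p+j}$ with $j=Cm$. By Lemma \ref{l:extremal}, each term of $g=\sum T(gc_i)^pc_i^*$ has $x$-value at least $x(g)-\sigma$. Also $y(c_i')-y(\Delta)\ge x(c_i^*)-2Md_M(x,y)$. So Lemma \ref{l:growth} applies with $\tau=\sigma+2Md_M(x,y)$, which proves (1).

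For (2), choose $i$ for $z=g$ as in Lemma \ref{l:extremal}, and compare with
\[ p\,y(T(gc_i))\ge y(gc_i)-(p-1)A(y). \]
We see that Lemma \ref{l:growth} applies with $x$ and $y$ exchanged, and with
\[ \tau=\sigma+Md_M(x,y)+(p-1)(A(y)-A(x))_+. \qedhere \]
\end{proof}

The next lemma turns one-sided convergence into convergence for $d$.

\begin{lemma}\label{l:rigid}
Let $w\in\cV$ with $\err_w(m)=0$, and let $\Delta$ be as in \eqref{e:dual} for $w$. Let $y_t\in\cV$ satisfy $y_t(g)\ge w(g)-\delta_t\deg g$ for $0\ne g\in R$. Suppose that, as $t\to0$,
\[ \delta_t\to0,\qquad y_t(\Delta)\le w(\Delta)+o(1),\qquad A(y_t)\le A(w)+o(1). \]
Then $d(w,y_t)\to0$.
\end{lemma}

\begin{proof}
Write $y=y_t$. By Proposition \ref{p:distance}, it is enough to show that $y\le w+o(1)$ uniformly on $R_M\setminus\{0\}$, for fixed $M$.

Let $c_1,\dots,c_P\in R_j$ be the orthogonal basis for $w$. We have $y(c_i^*)\ge w(c_i^*)-o(1)$. If $z=\sum a_i^pc_i$, then $a_i=T(zc_i^*)$, so Lemma \ref{l:extremal} gives
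\[ p\,y(a_i)\ge y(z)+y(c_i^*)-(p-1)A(y)\ge y(z)-w(c_i)-o(1), \]
uniformly in $z$. On the other hand, $w(z)=\min_i(p\,w(a_i)+w(c_i))$. Define $W_0=k$ and $W_{e+1}=\{\sum a_i^pc_i:a_i\in W_e\}$. By induction on $e$, we get $y\le w+o(1)$ uniformly on $W_e\setminus\{0\}$.

The set $W_e\subseteq R_{jq}$ is a $k^q$-vector space of dimension $P^e=q^n[k:k^q]$. For $0\ne g\in R_M$, the $k$-codimension of $gR_{jq-M}$ in $R_{jq}$ is $O(q^{n-1})$, independently of $g$. Fix $e$ so large that it is less than $q^n$. Then the associated graded spaces of $W_e$ and $gR_{jq-M}$ for $w$ meet nontrivially in that of $R_{jq}$. So there are $0\ne z\in W_e$ and $s\in R_{jq-M}$ with $w(z-gs)>w(z)$.

Since $w$ takes finitely many values on $R_{jq}$, the gap in this inequality is bounded below independently of $g$. For small $t$ we therefore have $y(z-gs)>y(z)$, and so $y(gs)=y(z)\le w(gs)+o(1)$. As $y(s)\ge w(s)-o(1)$, the lemma follows.
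\end{proof}

\subsection{Counting values}

\begin{lemma}\label{l:count}
Let $x\in\cV$, and let $Q_1,\dots,Q_L$ be positive integers.
\begin{enumerate}
\item Let $u_1,\dots,u_L$ be fractions of degree at most $B$ with nonzero values. If $|x(u_{l-1})|\ge Q_l|x(u_l)|$ for $l\ge2$, then $Q_1\cdots Q_L\le C(B\sum Q_l)^n$.
\item Let $m_0\le\dots\le m_L$. If $\err_x(m_{l-1})\ge(Q_l+1)\err_x(m_l)>0$ for $1\le l\le L$, then $Q_1\cdots Q_{L-1}\le C(m_L\sum Q_l)^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), we have $\sum_{i>l}(Q_i-1)|x(u_i)|<|x(u_l)|$. So the products $\prod u_l^{a_l}$ with $0\le a_l<Q_l$ have distinct values, and are linearly independent over $k$. After clearing a common denominator they lie in $R_{B\sum Q_l}$. Now use (F1).

In (2), the positive numbers $\gamma_l=(p-1)(\alpha_x(m_l)-\alpha_x(m_{l-1}))$ are values of fractions of degree at most $2pm_L$, and $\gamma_l\ge Q_l\gamma_{l+1}$. Apply (1) to $\gamma_2,\dots,\gamma_L$.
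\end{proof}

\section{Two deformations of valuations}\label{s:deform}

\subsection{Fibers}
Let $\kappa\ge m_*$ and $0\le N\le n$. Let $f_1,\dots,f_N\in R_\kappa$ be algebraically independent over $k$. Let $\nu$ be a valuation of $K_0=k(f_1,\dots,f_N)$ that is monomial in the $f_i$, with arbitrary real weights. We call
\[ \cF=\{x\in\cV:x|_{K_0}=\nu\} \]
a \emph{fiber of rank $N$ and degree $\kappa$}. The fiber of rank zero is $\cV$. Fix a fiber for this section, and put $R'=K_0R\subseteq K$.

Write $a\in K_0$ as a quotient of polynomials in the $f_i$ whose denominator is a $q$-th power. Splitting the numerator into monomials gives a finite sum
\begin{equation}\label{e:split}
a=\sum_ia_i^qr_i,\qquad a_i\in K_0,\quad r_i\in K_0\cap R_{n\kappa q},\quad \nu(a_i^qr_i)\ge\nu(a).
\end{equation}
In particular, $T(R')\subseteq R'$. For $x\in\cF$, let $\widehat K_0R$ be the ring generated by $R$ and the completion $\widehat K_0$ inside the completion of $K$ at $x$.

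\begin{lemma}\label{l:finite}
Let $x\in\cF$. If $\widehat K_0R$ is finite-dimensional over $\widehat K_0$, then
\[ \err_x(p(n+1)\kappa)=0. \]
\end{lemma}

\begin{proof}
The ring $\widehat K_0R$ is then a field containing $K$. Choose a basis $b_l\in R$ for it over $\widehat K_0$. Since $\widehat K_0$ is complete, there is $C_x$ with $x(\sum a_lb_l)\le\min x(a_lb_l)+C_x$ for all $a_l\in\widehat K_0$.

Given $e$, choose $z\in K$ with $T^ez=1$ and $x(z)\ge(q-1)A(x)-1$. Approximate its coefficients by elements of $K_0$ and apply \eqref{e:split}. This writes $z$ as a sum of an element $z'$ with $x(T^ez')>0$, and of terms $a^qg$ with
\[ a\in K_0,\qquad g\in R,\qquad \deg g\le n\kappa q+\max_l\deg b_l,\qquad x(a^qg)\ge x(z)-C_x. \]
For one of these terms, $x(aT^eg)\le0$. Then $x(g)-q\,x(T^eg)\ge(q-1)A(x)-1-C_x$. For large $e$, (F2) and \eqref{e:iterate} give $\frac q2\err_x(p(n+1)\kappa)\le1+C_x$. Let $e\to\infty$.
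\end{proof}

\subsection{Order functions}
An \emph{order function} is a map $\chi\colon R'\to\R\cup\{\infty\}$ that extends $\nu$, is bounded above by some element of $\cF$, and satisfies
\[ \chi(z+z')\ge\min(\chi(z),\chi(z')),\qquad\chi(zz')\ge\chi(z)+\chi(z'). \]
Let $\cM(\chi)$ be the set of semivaluations $y\ge\chi$ on $R'$. They all extend $\nu$, and we regard them as points of $\cX$. Apply Berkovich's theorems to the completion of $R'$ for the norm $\exp(-\chi)$. We find that $\cM(\chi)$ is compact, and that
\[ \chi^{h}(z):=\lim_{j\to\infty}\chi(z^j)/j=\min_{y\in\cM(\chi)}y(z). \]

The following lemma is our source of valuations with small log discrepancy. It is an analogue of the fact that $p^{-1}$-linear maps extend to the normalization. Its proof follows that of Bauer's maximum principle.

\begin{lemma}\label{l:peak}
Let $\chi$ be an order function, and suppose $p\,\chi(Tz)\ge\chi(z)-(p-1)a$ for all $z\in R'$. For every nonzero $G\in R'$ there is $y\in\cM(\chi)\cap\cF$ with
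\[ y(G)=\chi^h(G)\qquad\text{and}\qquad A(y)\le a. \]
\end{lemma}

\begin{proof}
After multiplying by an element of $K_0^\times$, we may assume $G\in R$. Call $(H,h)\in R^2$ a \emph{fixed pair} if $T(Hh)=h\ne0$. Call a nonempty compact set $Y\subseteq\cM(\chi)$ \emph{stable} if
\[ \min_{y\in Y}y(H)\le(p-1)\Big(\min_{y\in Y}y(h)+a\Big)\quad\text{for all fixed pairs }(H,h). \]
For a fixed pair, $h=T^e(H^{(q-1)/(p-1)}h)$. Letting $e\to\infty$ gives $\chi(h)\ge\chi^h(H)/(p-1)-a$. So $\cM(\chi)$ is stable.

Let $Y$ be stable, and let $r\in R$ have a finite minimum $\mu$ on $Y$. Let $Y'$ be the subset where this minimum is attained. By compactness, for any $g\in R$,
\[ \min_Yy(gr^j)-j\mu\ \longrightarrow\ \min_{Y'}y(g)\qquad(j\to\infty). \]
If $(H,h)$ is a fixed pair, so is $(Hr^{j(p-1)},hr^j)$. It follows that $Y'$ is stable. By compactness again, the intersection of a chain of stable sets is stable.

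By Zorn's lemma, the minimum locus of $G$ in $\cM(\chi)$ contains a minimal stable set. Every $r\in R$ is constant on this set, so it is a single point $y$. If $g\in R$ and $y(Tg)<\infty$, then $(g\,T(g)^{p-2},T(g)^2)$ is a fixed pair. Stability gives $y(g)-p\,y(Tg)\le(p-1)a$. Thus $A(y)\le a$.
\end{proof}

We apply this to the following order functions. Let $v,w\in\cF$, $t\in[0,1]$, and $s\ge t\,d(v,w)$. Set $A_t=(1-t)A(w)+tA(v)$, and define
\begin{equation}\label{e:chi}
\begin{split}
\omega_s(g)&=(1-t)w(g)+t\,v(g)-s\deg g\qquad(0\ne g\in R),\\
\chi_s(z)&=\sup\Big\{\min_i\big(\nu(a_i)+\omega_s(g_i)\big): z=\sum_i a_ig_i,\ a_i\in K_0,\ 0\ne g_i\in R\Big\}.
\end{split}
\end{equation}
Then $\chi_s\le w$ is an order function. The set $\cM(\chi_s)$ consists of the semivaluations extending $\nu$ with $y\ge\omega_s$ on $R\setminus\{0\}$. In the notation of \eqref{e:split}, $T^e(ag)=\sum a_iT^e(r_ig)$. Applying (F2) and \eqref{e:iterate} to each $r_ig$ gives
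\begin{equation}\label{e:key}
\begin{split}
\chi_s(T^e(ag))\ge{}&\frac{\nu(a)+\omega_s(g)-(q-1)A_t}{q}-(n+1)\kappa s\\
&+\frac t2\,\err_v\Big(\frac{p\deg g}{q}+p(n+1)\kappa\Big).
\end{split}
\end{equation}
The case $e=1$ shows that Lemma \ref{l:peak} applies to $\chi_s$, with the bound $A_t+2(n+1)\kappa s$.

\subsection{Adding a monomial variable}

\begin{proposition}\label{p:retract}
Let $x\in\cF$, $m\ge p(n+1)\kappa$, and $M\ge Cm$. Suppose $\err_x(m)>0$. Then there are $y\in\cF$ and $f_{N+1}\in R_M$ such that $y$ is monomial in $f_1,\dots,f_{N+1}$, agrees with $x$ on $R_M$, and satisfies
\[ A(y)\le A(x)+C\kappa\,\err_x(m)/M,\qquad d(x,y)\le C\,\err_x(m)/M. \]
\end{proposition}

\begin{proof}
The last inequality follows from the other assertions and Proposition \ref{p:distance}(2).

\emph{Step 1: the residue class of $x$.}
Let $b_1,\dots,b_\ell$ be an $x$-orthogonal $k$-basis of $R_M$. The associated graded ring $\gr_\nu K_0$ is noetherian, and its nonzero homogeneous elements are units. Grade $S=(\gr_\nu K_0)[Z_1,\dots,Z_\ell]$ by $\deg Z_j=x(b_j)$.

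Let $y$ be a semivaluation on $R'$ that extends $\nu$ and has $y(b_j)\ge x(b_j)$ for all $j$. It determines a homogeneous prime $\fp_y\subset S$: an element of degree $\gamma$, lifted term by term to $F\in K_0[Z]$, lies in $\fp_y$ exactly when $y(F(b))>\gamma$. There are two possibilities. If $\fp_y\cap(\gr_\nu K_0)[Z_j]=0$ for some $j$, then $y$ is monomial in $f_1,\dots,f_N,b_j$. Otherwise $S/\fp_y$ is finite over $\gr_\nu K_0$, and $\fp_y$ is maximal among proper homogeneous ideals.

If $x$ is of the first kind, take $y=x$. If not, choose finitely many homogeneous generators of $\fp_x$, including a monic polynomial in each $Z_j$. Let $\gamma_i$ be their degrees and $F_i$ their lifts, and put $G_i=F_i(b)\in R'$. For semivaluations $y$ on $R'$ extending $\nu$, set
\[ \pi(y)=\min_i(y(G_i)-\gamma_i),\qquad U=\{y:\pi(y)>0\}. \]
Then $x\in U$. For $y\in U$, the monic polynomials force $y(b_j)\ge x(b_j)$, and then $\fp_y=\fp_x$ by maximality. Considering linear forms, we see that $y=x$ on $R_M$.

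Let $\delta=C\err_x(m)/M$, and let $\chi$ be the order function \eqref{e:chi} with $v=w=x$ and $s=\delta$. By Proposition \ref{p:distance}(1),
\begin{equation}\label{e:U}
U\subseteq\cM(\chi).
\end{equation}
Lemma \ref{l:peak} applies to $\chi$ with $a=A(x)+2(n+1)\kappa\delta$. We will find a boundary point of $U$ with $A\le a$.

\emph{Step 2: a point outside $U$.}
For $0\ne z\in R'$, let $\deg'z$ be the least $D$ with $z\in K_0R_D$. By Lemma \ref{l:finite}, some generator $g\in R_1$ is transcendental over $\widehat K_0$. Choose a valuation $y_1$ of the fraction field of $\widehat K_0R$ that extends the valuation of $\widehat K_0$ and has $y_1(g)\ne x(g)$. Then $y_1\notin U$.

Let $\Lambda(D)$ be the supremum of $x-y_1$ on $K_0R_D\setminus\{0\}$. It is finite, because $\widehat K_0R_D$ is finite-dimensional over the complete field $\widehat K_0$. By (F2), (F3), and \eqref{e:split}, we have $\Lambda(D)\le p\Lambda(D/p+j)+\tau$ for some $j$ and $\tau$. Lemma \ref{l:growth} shows that $y_1\ge x-s\deg'$ for all large $s$.

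\emph{Step 3: two concave families.}
For $s\ge0$ and $t\in[0,1]$, define order functions
\begin{align*}
\phi_s(z)&=\sup\ \min_i\big(x(z_i)-s\deg'z_i\big),\\
\psi_t(z)&=\sup\ \min_i\big((1-t)x(z_i)+t\,\chi(z_i)\big).
\end{align*}
The suprema are over finite decompositions $z=\sum z_i$ with $0\ne z_i\in R'$. Both functions are at most $x$, and $\phi_0=\psi_0=x$. Their spectra are given by $y\ge x-s\deg'$ and by $y\ge(1-t)x+t\chi$, respectively. Lemma \ref{l:peak} applies to $\psi_t$ with the bound $a$, since it applies to both $x$ and $\chi$.

For fixed $z\ne0$, these functions are concave in the parameter. To see this, first restrict the decompositions to a finite-dimensional $k$-subspace of $R'$ containing $z$. Any two finite filtrations of this subspace have a common adapted basis, and the expansion of $z$ in such a basis is an optimal decomposition. So the restricted supremum is a minimum of affine functions. Now pass to the increasing limit over all subspaces.

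It follows that $\phi_s^h(z)$ and $\psi_t^h(z)$ are concave. So are
\[ \pi_1(s)=\min_{\cM(\phi_s)}\pi=\min_i(\phi_s^h(G_i)-\gamma_i)\qquad\text{and}\qquad\pi_2(t)=\min_{\cM(\psi_t)}\pi. \]
Both take their maximum $\pi(x)$ at $0$, and this maximum is finite because $y_1\notin U$. Hence $\pi_1$ is continuous on $[0,\infty)$, and $\pi_2$ is continuous on $[0,1)$.

\emph{Step 4: reaching the boundary.}
Let $0<\beta<\pi(x)$. By Step 2, $\pi_1(s)\le0$ for large $s$. So there are $0<s<s'$ with $\pi_1(s)=\beta$ and $\pi_1(s')>0$. Then $\cM(\phi_{s'})\subseteq U$, so $\phi_{s'}^h\ge\chi$ by \eqref{e:U}. With $t_0=s/s'<1$, concavity gives
\[ \phi_s^h\ge(1-t_0)x+t_0\chi. \]
Thus $\cM(\phi_s)\subseteq\cM(\psi_{t_0})$, and $\pi_2(t_0)\le\beta$. By continuity, $\pi_2(t)=\beta$ for some $t\le t_0$. Apply Lemma \ref{l:peak} to $\psi_t$ and to a $G_i$ that realizes this minimum. We obtain $y_\beta\in U$ with $\pi(y_\beta)=\beta$ and $A(y_\beta)\le a$.

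Let $y\in\cM(\chi)$ be a cluster point of the $y_\beta$ as $\beta\to0$. Then $A(y)\le a$, $y=x$ on $R_M$, and $\pi(y)=0$. Membership in $\fp_y$ is given by a strict inequality, so $\fp_y\subseteq\fp_x$. The inclusion is proper because $\pi(y)=0$. Thus $\fp_y$ is not maximal, and $y$ is of the first kind.
\end{proof}

\subsection{Moving toward a valuation with positive error}
If $T^{e_0}(Hh)=h\ne0$ and $q_0=p^{e_0}$, then $y(H)/(q_0-1)-y(h)$ is a lower bound for $A(y)$. We show that it can be made to drop, at a rate given by the error at $v$, by moving toward $v$.

\begin{proposition}\label{p:move}
Let $v,w\in\cF$ with $d(v,w)\le d_0$. Let $H,h\in R$ satisfy $T^{e_0}(Hh)=h\ne0$ and $\deg H\le(q_0-1)m$, where $q_0=p^{e_0}>1$ and $m\ge(n+1)\kappa$. Put $\rho=\err_v(5pm)$, and suppose $0<\rho\le md_0$. Let $t\in(0,1]$ and $\delta=td_0$. Then there is $y\in\cF$ with
\begin{gather*}
y(g)\ge w(g)-3\delta\deg g\ \ (0\ne g\in R),\qquad y(H)\le w(H),\\
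A(y)\le A_t+C\kappa\delta,\qquad
\frac{y(H)}{q_0-1}-y(h)\le A_t+C\kappa\delta-\frac{t\rho}{16}.
\end{gather*}
\end{proposition}

\begin{proof}
For $s\in[\delta,2\delta]$, take $\chi_s$ from \eqref{e:chi}, and put $\mu(s)=\chi_s^h(H)/(q_0-1)$. On $R$ we have $w-3\delta\deg\le\chi_s\le w$. So $\mu$ takes values in an interval of length $3\delta m$. Let $J=\lceil8md_0/\rho\rceil$ and $\beta=\delta/J$, so that
\[ t\rho/16\le m\beta\le t\rho/8. \]
Dividing $[\delta,2\delta]$ into $J$ equal parts, we find $s\in[\delta,2\delta-\beta]$ with
\[ \mu(s+\beta)\ge\mu(s)-3m\beta. \]

Let $q=p^e$ be a large power of $q_0$, and put $z=H^{(q-1)/(q_0-1)}h$. Then $T^ez=h$. We can write $z=\sum a_ig_i$ with
\[ \nu(a_i)+\omega_{s+\beta}(g_i)\ge q\,\mu(s+\beta)-o(q). \]
Since $\omega_s=\omega_{s+\beta}+\beta\deg$, the estimate \eqref{e:key} gives
\begin{align*}
\chi_s(h)\ge{}&\mu(s)-3m\beta-A_t-2(n+1)\kappa\delta-o(1)\\
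&+\min_i\Big[\frac{\beta\deg g_i}{q}+\frac t2\,\err_v\Big(\frac{p\deg g_i}{q}+p(n+1)\kappa\Big)\Big].
\end{align*}
If $\deg g_i\ge4mq$, the first term in the bracket is at least $4m\beta$. Otherwise the second is at least $t\rho/2\ge4m\beta$. Letting $e\to\infty$, we get
\[ \mu(s)-\chi_s(h)\le A_t+2(n+1)\kappa\delta-t\rho/16. \]
Now apply Lemma \ref{l:peak} to $\chi_s$ with $G=H$.
\end{proof}

\section{Valuations of finite slope}\label{s:slope}

\begin{theorem}\label{t:induction}
Let $0\le N\le n$ and $\theta>0$. For all sufficiently large $\kappa$, the following holds. If $\cF$ is a fiber of rank $N$ and degree $\kappa$, and $v\in\cF$ has slope at most $\kappa$ on $\cF$, then $\err_v(\kappa^{1+\theta})=0$.
\end{theorem}

Theorem C follows from the case $N=0$, applied with $\theta/2$, together with Lemma \ref{l:basis} and Corollary \ref{c:abh}. Note that its hypothesis persists when $\kappa$ is increased.

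We use descending induction on $N$. The case $N=n$ follows from Lemma \ref{l:finite}. Let $N<n$, and assume the theorem in rank $N+1$ for every $\theta$. Then there is a function $b(\kappa)=\kappa^{1+o(1)}$, with $b(\kappa)\ge\kappa$, such that for large $\kappa$:
\begin{equation}\label{e:IH}
\begin{gathered}
\text{if $y$ has slope at most $\kappa$ on a fiber of rank $N+1$ and degree $\kappa$,}\\
\text{then }\err_y(b(\kappa))=0.
\end{gathered}
\end{equation}

Fix $0<\theta\le1/2$. Call a function $\Theta(\kappa)\ge1$ \emph{subpolynomial} if $\log\Theta(\kappa)/\log\kappa\to0$. Such functions never depend on the fiber or on a valuation. We take $\kappa$ large in terms of $\theta$ and of the finitely many subpolynomial functions that occur. From now on $\cF$ is a fiber of rank $N$ and degree $\kappa$, and slopes are taken on $\cF$ unless we say otherwise.

\subsection{Approximation by valuations with zero error}

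\begin{proposition}\label{p:regularize}
For every subpolynomial $\Theta$ there is a subpolynomial $\Theta'$ with the following property for large $\kappa$. Let $\kappa^{1+\theta/6}\le\eta\le m\le\kappa^2$ and $D>0$. Suppose that $w\in\cF$ has slope at most $\eta$, that $z\in\cF$, and that
\[ \err_w(m)\le mD,\qquad d(w,z)\le D,\qquad A(z)\le A(w)+\eta D. \]
Then there is $x\in\cF$, of slope at most $\Theta'\eta$, with
\[ \err_x(\Theta'm)=0,\qquad d(z,x)\le D/\Theta,\qquad A(x)\le A(w)+C\eta D. \]
\end{proposition}

\begin{proof}
By \eqref{e:lip}, $\err_z(m)\le5mD$. Fix an even integer $L\ge100n/\theta$, and then a large constant $C_1$. Put
\[ G=C_1\Theta,\qquad m_0=Gm,\qquad m_{l+1}=b(C_1m_l),\qquad\lambda=\eta/m\le1. \]
The ratio $m_L/m$ has a subpolynomial bound. For $0\le l\le L$, define
\[ \Phi_l(y)=A(y)+G\eta\,d_{m_0}(z,y)+\lambda\sum_{i=1}^l\err_y(m_i). \]
Thus $\Phi_l=(1+\lambda l)A+\Psi_l$, where $\Psi_l(y)$ depends only on the restriction of $y$ to $R_{m_l}$. By \eqref{e:lip}, $\Psi_l$ is Lipschitz for $d$, with constant $G\eta+3\lambda Lm_l$.

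We have $\Phi_L(z)\le A(z)+5L\eta D$. Suppose $y\in\cF$ and $\Phi_0(y)\le A(z)+5L\eta D$. The slope bound at $w$ gives $A(y)\ge A(z)-2\eta D-\eta\,d(z,y)$, whence
\[ G\,d_{m_0}(z,y)\le(5L+2)D+d(z,y). \]
Proposition \ref{p:distance}(2) gives $d(z,y)\le C\,d_{m_0}(z,y)+CD/G$. If $C_1$ is large, these inequalities imply $d(z,y)\le D/\Theta$. In particular $\Phi_0$, and hence every $\Phi_l$, is bounded below on $\cF$.

The valuations extending $\nu$ at finite distance from $z$ form a complete metric space. The function $\Phi_l$ is lower-semicontinuous on it, with value $\infty$ outside $\cF$. Apply \eqref{e:ekeland} to $\Phi_L$ and $z$, and let $x\in\cF$ be the resulting point. It satisfies the required bounds on $d(z,x)$ and $A(x)$. Its slope is at most $1+G\eta+3L\eta\,m_L/m$, which is bounded by a subpolynomial multiple of $\eta$. It remains to show that $\err_x(m_L)=0$.

Suppose not, and let $1\le l<L$. Apply Proposition \ref{p:retract} to $x$ with the degrees $m_{l-1}$ and $m_l$. We get a point $y$ in a fiber $\cF'\subseteq\cF$ of rank $N+1$ and degree $m_l$. Since $y=x$ on $R_{m_l}$, we have $\Psi_l(y)=\Psi_l(x)$. Therefore
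\[ \Phi_l(y)+d(x,y)\le\Phi_l(x)+C\kappa\,\err_x(m_{l-1})/m_l. \]
Apply \eqref{e:ekeland} in the same way to $\Phi_l$ on $\cF'$, starting from $y$. The resulting point $y'$ has slope at most $1+G\eta+3Lm_l\le C_1m_l$ on $\cF'$. By \eqref{e:IH}, $\err_{y'}(m_{l+1})=0$, so $\Phi_L(y')=\Phi_l(y')$. The defining properties of $x$ and $y'$ now give
\[ \Phi_L(x)\le\Phi_l(y')+d(x,y')\le\Phi_l(y)+d(x,y). \]
But $\Phi_L(x)\ge\Phi_l(x)+\lambda\,\err_x(m_{l+1})$, and $\lambda m_l\ge\eta$. We conclude that
\[ \err_x(m_{l+1})\le C\kappa^{-\theta/6}\,\err_x(m_{l-1}). \]
Apply Lemma \ref{l:count}(2) to $m_0,m_2,\dots,m_L$, with every $Q_l$ equal to $Q=\lfloor\kappa^{\theta/7}\rfloor$. It yields $Q^{L/2-1}\le C(m_LLQ)^n\le\kappa^{4n}$. This is false for large $\kappa$, by the choice of $L$.
\end{proof}

\subsection{A degree at which the error decays slowly}
For the rest of this section, suppose that $v\in\cF$ has slope at most $\kappa$ and $\err_v(\kappa^{1+\theta})>0$. We derive a contradiction for large $\kappa$. Put $a=\lceil20n/\theta\rceil+1$.

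\begin{lemma}\label{l:slow}
There is $j\in[\kappa^{1+\theta/3},\kappa^{1+2\theta/3}]$ such that $\err_v(\lambda j)\ge\lambda^{-a}\err_v(j)$ for all integers $\lambda$ with $1\le\lambda\le\kappa^{1/a}$.
\end{lemma}

\begin{proof}
Otherwise, start from $j_0=\kappa^{1+\theta/3}$, and choose $j_l=\lambda_lj_{l-1}$ with
\[ 2\le\lambda_l\le\kappa^{1/a},\qquad\err_v(j_l)<\lambda_l^{-a}\err_v(j_{l-1}). \]
Stop at the first $L$ with $j_L>\kappa^{1+2\theta/3}$. Then $j_L\le\kappa^{1+\theta}$ and $L\le1+\log_2\kappa$. Put $Q_l=\lambda_l^a-1$, so that $\lambda_l^{a-1}\le Q_l\le\kappa$. Lemma \ref{l:count}(2) gives
\[ \kappa^{(a-1)\theta/3}\le Q_1\cdots Q_L\le C\kappa\,(j_LL\kappa)^n\le\kappa^{3n+1}. \]
This contradicts the choice of $a$.
\end{proof}

Fix such a $j$. Put $d_0=\err_v(j)/j>0$ and $\eta_0=\kappa^{1+\theta/6}$. For a subpolynomial $\Theta$, call $w\in\cF$ \emph{$\Theta$-good} if
\[ d(v,w)<d_0,\qquad\err_w(\Theta j)=0,\qquad w\text{ has slope at most }\Theta\eta_0. \]
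Apply Proposition \ref{p:regularize} with $w=z=v$, $m=j$, $\eta=\eta_0$, $D=d_0$, and $\Theta=2$. It shows that a $\Theta_0$-good point exists for some subpolynomial $\Theta_0$.

\subsection{Creating small values}
Put $B=\kappa^{2n+2}$.

\begin{proposition}\label{p:small}
For every subpolynomial $\Theta$ there is a subpolynomial $\Theta^+$ with the following property for large $\kappa$. For every $\Theta$-good $w$ and every $\varepsilon>0$, there are a $\Theta^+$-good $x$ and a fraction $u$ of degree at most $B$ with
\[ d(w,x)<\varepsilon\qquad\text{and}\qquad0<|x(u)|<\varepsilon. \]
\end{proposition}

\begin{proof}
Put $m=\Theta j$ and $\eta=\Theta\eta_0$. Let $M=Cm$ be large enough for Proposition \ref{p:distance}. Let $c_i$ and $\Delta$ be attached to $w$ and $m$ by Lemma \ref{l:basis} and \eqref{e:dual}. Here $\sigma=0$.

\emph{Step 1: a lower bound for $A$ that is sharp at $w$.}
Let $r$ be the product of the elements of a $w$-orthogonal $k$-basis of $R_{2M}$. Put $\ell=\dim R_{2M}$, and choose $q_0=p^{e_0}$ with $\ell\le q_0<p\ell$. Apply Lemma \ref{l:extremal} $e_0$ times, starting from $r\Delta$. We obtain a product $c=\prod_{i<e_0}c_{l_i}^{p^i}$ such that $h_1=T^{e_0}(r\Delta c)$ satisfies
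\[ q_0\,w(h_1)=w(r\Delta c)-(q_0-1)A(w). \]
We have $\deg(r\Delta c)\le Cmq_0$, so $\deg h_1\le Cm$. Put $H=r\Delta c\,h_1^{q_0-2}$ and $h=h_1^2$. Then $T^{e_0}(Hh)=h$. Choose $m_1=Cm$ so that $h\in R_{m_1}$, and so that $H$, $H/r$, and $H/\Delta$ lie in $R_{(q_0-1)m_1}$. The function
\[ \varphi(y)=\frac{y(H)}{q_0-1}-y(h) \]
is $2m_1$-Lipschitz for $d$, and $\varphi(w)=A(w)$.

\emph{Step 2: construction of $x$.}
The function $\Lambda=\lceil5pm_1/j\rceil^a$ is subpolynomial. By Lemma \ref{l:slow},
\[ jd_0/\Lambda\le\err_v(5pm_1)\le jd_0. \]
Let $t>0$ be small, and put $\delta=td_0$. The slope bound at $v$ gives $A(v)\le A(w)+\kappa d_0$, so $A_t\le A(w)+\kappa\delta$. Proposition \ref{p:move} provides $y\in\cF$ with $y\ge w-3\delta\deg$, with $y(H)\le w(H)$, and with
\begin{equation}\label{e:drop}
A(y)\le A(w)+C\kappa\delta,\qquad\varphi(y)\le A(w)+C\kappa\delta-\frac{\delta j}{16\Lambda}.
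\end{equation}
Applying the lower bound for $y$ to $H/r$ and $H/\Delta$, we get
\begin{equation}\label{e:factors}
y(r)\le w(r)+3\delta m_1q_0,\qquad y(\Delta)\le w(\Delta)+3\delta m_1q_0.
\end{equation}
By Lemma \ref{l:rigid}, the number $D=d(w,y)+\delta$ tends to $0$ with $t$.

Apply Proposition \ref{p:regularize} to $w$ and $z=y$, with the subpolynomial function $\Xi=\Lambda(m_1/j)\log\kappa$. We get a point $x$ with
\begin{equation}\label{e:x}
d(y,x)\le D/\Xi,\qquad d(w,x)\le2D,\qquad-2\eta D\le A(x)-A(w)\le C\eta D.
\end{equation}
The lower bound for $A(x)$ is the slope bound at $w$. For small $t$, the point $x$ is $\Theta^+$-good, with $\Theta^+=\Theta\,\Xi'$.

Suppose the conclusion fails for $w$ and $\varepsilon$. Then, for all small $t$,
\begin{equation}\label{e:gap}
\text{every fraction $u$ of degree at most $B$ with $|x(u)|<\varepsilon$ has $x(u)=0$.}
\end{equation}

\emph{Step 3: $D\le C\delta$.}
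Put $\delta'=3\delta+D/\Xi$. By \eqref{e:factors} and \eqref{e:x},
\[ x\ge w-\delta'\deg,\qquad x(r)\le w(r)+Cm\ell\delta'. \]
Let $0\ne g\in R_M$, and put $\ell'=\dim R_M\ge\ell/C$. Multiply a $w$-orthogonal basis of $R_M$ by $g$, and extend it to a $w$-orthogonal basis of $R_{2M}$. The product of this basis has the form $g^{\ell'}s$ with $s\in R_{2M\ell}$, and it has the same $w$-value as $r$. So $g^{\ell'}s/r$ is a fraction of degree at most $2M\ell\le B$ whose $x$-value has absolute value at most $4BD$. For small $t$, independently of $g$, \eqref{e:gap} shows that $x(g^{\ell'}s)=x(r)$. Hence
\[ \ell'\,(x(g)-w(g))=(x(r)-w(r))-(x(s)-w(s))\le Cm\ell\delta'. \]
Thus $d_M(w,x)\le C\delta'$, and Proposition \ref{p:distance}(2) gives $d(w,x)\le C\delta'+C\eta D/m$. By the triangle inequality,
\[ D\le C\delta+C\big(\Xi^{-1}+\eta/m\big)D. \]
The coefficient of $D$ on the right tends to $0$ as $\kappa\to\infty$. So $D\le C\delta$.

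\emph{Step 4: the contradiction.}
Since $\err_x(\Theta^+j)=0$, the number $(p-1)A(x)$ is the value of $x$ on a fraction $u_0$ of degree at most $p\Theta^+j$. Therefore
\[ (q_0-1)(A(x)-\varphi(x))=x\big(u_0^{(q_0-1)/(p-1)}h^{q_0-1}/H\big). \]
The fraction on the right has degree at most $Cq_0\Theta^+j\le B$. By \eqref{e:x}, both $A(x)$ and $\varphi(x)$ tend to $A(w)$ as $t\to0$. So \eqref{e:gap} gives $A(x)=\varphi(x)$ for small $t$. With \eqref{e:drop} and \eqref{e:x}, this yields
\[ A(w)-2\eta D\le\varphi(x)\le A(w)+C\kappa\delta-\frac{\delta j}{16\Lambda}+\frac{2m_1D}{\Xi}. \]
By Step 3 and the definition of $\Xi$, we obtain
\[ \frac j\Lambda\le C\eta+\frac{C}{\log\kappa}\cdot\frac j\Lambda. \]
This is false for large $\kappa$, because $j/\Lambda\ge\kappa^{1+\theta/3-o(1)}$ and $\eta=\kappa^{1+\theta/6+o(1)}$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{t:induction}]
Put $\Theta_{l+1}=\Theta_l^+$, and fix $\kappa$ large enough for $\Theta_0,\dots,\Theta_n$. This also fixes $B$. Let $Q$ be any positive integer. Starting from a $\Theta_0$-good point $w_0$, we construct $\Theta_l$-good points $w_l$ and fractions $u_l$ of degree at most $B$, for $1\le l\le n+1$, such that
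\[ w_l(u_l)\ne0,\qquad|w_l(u_{i-1})|>Q\,|w_l(u_i)|\quad(2\le i\le l). \]
These conditions are open for $d$. So Proposition \ref{p:small}, applied to $w_l$ with a sufficiently small $\varepsilon$, produces $w_{l+1}$ and $u_{l+1}$. Lemma \ref{l:count}(1) for $w_{n+1}$ now gives
\[ Q^{n+1}\le C\big(B(n+1)Q\big)^n, \]
which is false for large $Q$.
\end{proof}

\section{Proof of the Main Theorem}\label{s:lct}

Let $v$ compute $\lambda=\lct^\fq(\cD,\fa_\star)\in[0,\infty)$, and let $O$ be the local ring of $X$ at the center of $v$. Then $n=\dim O\ge1$, because $v(\fa_\star)>0$. In this section constants may depend on all of these data.

\subsection{Reduction to the standing setup}
We construct $(k,R,T)$ as in \S\ref{ss:setup}, with $\dim R=n$, and a local domain $(S,\fn)$ containing $O$. The valuation $v$ will define a point of $\cV$ with the same value group and residue field, and the following will hold.
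\begin{enumerate}
\item[(a)] The ideal $\fn$ is generated by elements of $S\cap R_1$. Every element of $S$ is congruent modulo $\fn^i$ to an element of $S\cap R_{Ci}$.
\item[(b)] Every $y\in\cV$ with $d(v,y)$ small defines a valuation on $S$ centered at $\fn$.
\item[(c)] There are $0\ne s\in S$ and a nonempty set of pairs $(h,e)$, with $0\ne h\in S$ and $e\ge1$, such that for these $y$
\[ A(y;\cD)=A(y)+y(s)-\mu(y),\qquad\mu(y)=\inf_{(h,e)}\frac{y(h)}{p^e-1}. \]
\end{enumerate}

Suppose first that $X$ is regular and $F$-finite. Take $S=\widehat O=k[\![z_1,\dots,z_n]\!]$ and $R=k[z_1,\dots,z_n]$. Semivaluations centered at the closed point of $O$, of $S$, or at the origin of $R$ correspond to one another by restriction and continuity. This preserves value groups and residue fields. Generators of the $p^{-1}$-linear maps on $O$ and on $R$ extend continuously to generators on $S$, and these differ by a unit. For a fixed $a$, the inequality
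\[ p\,y(Tg)\ge y(g)-(p-1)a \]
holds on $S$ if it holds on a dense subring. So the log discrepancies computed on the three rings agree. When they are finite, the argument following (F3) shows that $y$ is a valuation on all three. They are finite for $v$, by \eqref{e:twist}. Now (a) and (b) are clear. Every $p^{-e}$-linear map on $O$ is the $e$-th power of the generator, multiplied on the right by an element $h\in O$. So \eqref{e:twist} gives (c) with $s=1$.

Suppose next that $X$ is a normal variety, and take $S=O$. Adjoin to the ground field lifts of a transcendence basis of $O/\fn$. This gives an $F$-finite field $k\subset O$, over which $O$ is the localization of a finitely generated domain $B$ at a maximal ideal. Choose $0\ne s_0\in B$ such that $R=B[1/s_0]$ is regular and has a generator $T$. Among the generators of $R$, include generators of $B$ and of its maximal ideal. Then (a) holds, because $O/\fn$ is finite over $k$.

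If $d(v,y)$ is small, then for each generator of $B$, a monic polynomial in it over $k$ has positive $y$-value. Hence $y\ge0$ on $B$. As $y$ is positive on the generators of the maximal ideal, we get (b).

For (c), let $E$ be a height one prime of $O$. Write $T=T_E\cdot u_E$, where $T_E$ is a generator on $O_E$. If $T^e\cdot b$ preserves $O$, then $u_E^{(q-1)/(p-1)}b\in O_E$. The element $u_E$ is a unit of $O_E$ unless $s_0\in E$. Since $O$ is normal, there is a fixed power $s$ of $s_0$ with $s^{q-1}b\in O$ for all such $e$ and $b$. Now \eqref{e:twist} gives (c), with $h=s^{q-1}b$.

\subsection{Computing valuations have finite slope}

\begin{proof}[Proof of the Main Theorem]
Let $y\in\cV$, and suppose first that $\delta=d(v,y)$ is small. We claim that
\begin{equation}\label{e:compare}
y(g)\ge(1-C\delta)\,v(g)\quad\text{for all }g\in S.
\end{equation}
We may assume $0\ne g\in\fn$. Put $i=\lceil v(g)/v(\fn)\rceil\le2v(g)/v(\fn)$. By (a), write $g=g_1+g_2$ with $g_1\in R_{Ci}$ and $g_2\in\fn^i$. Then $v(g_1)\ge v(g)$, so $y(g_1)\ge v(g)-Ci\delta$. Also $y(g_2)\ge i(v(\fn)-\delta)\ge v(g)-i\delta$. This proves \eqref{e:compare}.

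For a fixed nonzero $g\in S$, use the same decomposition with $i\,v(\fn)>v(g)$. Then $v(g_1)=v(g)$, and $y(g_2)>y(g_1)$ for small $\delta$. So $y(g)\le v(g)+\delta\deg g_1$. Applying this to $s$ and to an element of $\fq$ of least value, and using \eqref{e:compare}, we obtain
\begin{gather*}
y(s)\le v(s)+C\delta,\qquad y(\fq)\le v(\fq)+C\delta,\\
\mu(y)\ge\mu(v)-C\delta,\qquad y(\fa_\star)\ge v(\fa_\star)-C\delta>0.
\end{gather*}
By (c) and the definition of $\lambda$,
\[ A(y)\ge\lambda\,y(\fa_\star)+\mu(y)-y(s)-y(\fq), \]
with equality for $y=v$. Since $\lambda\ge0$, there is $\delta_0>0$ such that $A(y)\ge A(v)-C\delta$ whenever $\delta\le\delta_0$. For $\delta\ge\delta_0$, the inequality \eqref{e:lip} gives
\[ A(y)\ge\alpha_y(m_*)\ge A(v)-\err_v(m_*)-3m_*\delta\ge A(v)-C\delta. \]
So $v$ has finite slope on $\cV$. By Theorem C, it is an Abhyankar valuation of $K/k$. The residue field of $O$ is finite over $k$, and therefore $\ratrk(v)+\trdeg_X(v)=n$.
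\end{proof}

\begin{proof}[Proof of Theorem A]
Strong $F$-regularity gives $A(-;\cD)\ge0$ \cite[\S5]{Can}. So $\lambda\ge0$, and the Main Theorem applies. Canton's existence theorem \cite[Theorem C and \S7.3]{Can} states that each of the indicated generic points is the center of a valuation computing $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $\fa_m$ be the $m$-th power of the ideal of the closure of $c_X(v)$. Then $v$ computes $\lct^{\cO_X}(\cD,\fa_\star)=0$, and the Main Theorem applies.
\end{proof}

\end{document}
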